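\documentclass[a4paper,11pt,reqno]{article}
\usepackage[hmargin=3cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sa}{\mathsf a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}

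\title{The free energy of one-dimensional Bose gases\\ at fixed density and low temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Landau's phonon law for one-dimensional Bose gases whose pair potential is convex and has a singular core. At every density and every coupling strength, the free energy per unit length in the thermodynamic limit equals $e(\rho)-\pi T^2/(6c)+o(T^2)$ as $T\to0$. Here $e(\rho)$ is the exact ground state energy density and $c=\sqrt{2\rho e''(\rho)}$ is the speed of sound. The result covers the dipolar gas as well as potentials of finite range. The proof uses neither integrability nor a small parameter.
\end{abstract}

\section{Introduction}

Landau's theory of liquid helium \cite{Lan} starts from the premise that the only low-lying excitations of a Bose fluid are sound waves. In units where $\hbar=2m=1$, it predicts that at any fixed density $\rho$ the free energy density $f$ and the ground state energy density $e$ satisfy
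\begin{equation}\label{eq:Landau}
f(\rho,T)-e(\rho)\sim T\int_{\R^d}\log\big(1-e^{-c|p|/T}\big)\frac{\dd p}{(2\pi)^d}\quad\text{as }T\to0,\qquad c=\sqrt{2\rho e''(\rho)} .
\end{equation}
The right side equals $-\pi^2T^4/(90c^3)$ for $d=3$ and $-\pi T^2/(6c)$ for $d=1$. However strong the interaction is, it enters only through the compressibility of the ground state.

For the dilute gas in three dimensions, with scattering length $\mathfrak a$, Lee, Huang and Yang \cite{LHY} supported this picture by a microscopic calculation. Their formula for $e(\rho)$ was proved by Yau--Yin \cite{YauYin} and Fournais--Solovej \cite{FS}. Their prediction for the excitations was first addressed in the thermodynamic limit by Haberberger, Hainzl, Nam, Seiringer and Triay \cite{HHNST}. That paper bounds $f(\rho,T)$ from below by the free energy of Bogoliubov quasi-particles, up to an error $C(\rho\mathfrak a)^{5/2}(\rho\mathfrak a^3)^\nu$ with some $\nu>0$. A matching upper bound followed in \cite{HHST}, and strong potentials were treated in \cite{FGJMOT}. Very recently, condensation at fixed small density has been obtained for hard spheres \cite{OAI}.

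The errors in these free energy estimates do not decrease with the temperature. In \cite{HHNST} the error exceeds the whole thermal contribution once $T\ll\rho\mathfrak a(\rho\mathfrak a^3)^{\nu/4}$. Hence they do not reach \eqref{eq:Landau}, which concerns the limit $T\to0$ of one fixed gas. In that limit one has to subtract a ground state energy that is not known explicitly, with an error that tends to zero.

In one dimension, \eqref{eq:Landau} is the law of Affleck \cite{Aff} and Bl\"ote--Cardy--Nightingale \cite{BCN} with central charge one, and it is part of Haldane's Luttinger liquid hypothesis \cite{Hal}. It can be checked in integrable models, such as the Lieb--Liniger gas \cite{YY,DLP,Koz} and the Calogero--Sutherland gas \cite{Sut}. For non-integrable systems, Luttinger liquid correlations and relations between their parameters have been established at weak coupling by renormalization group methods \cite{BGPS,BM}. Low temperature asymptotics at fixed coupling are also known for the Heisenberg ferromagnet \cite{CGS}, whose ground state is explicit. We know of no published proof of \eqref{eq:Landau} for a non-integrable continuum gas at arbitrary coupling, in any dimension. This paper gives one for $d=1$ and convex potentials.

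\subsection{Main result}

Let $V\in C^2(0,\infty)$ be non-negative, with $V(x)\to0$ as $x\to\infty$. We assume that $V''(x)>0$ whenever $V(x)>0$, and that for some $\alpha>2$ and $\sigma>1$
\begin{equation}\label{eq:V}
C^{-1}x^{-\alpha-2}\le V''(x)\le Cx^{-\alpha-2}\ \text{ for small }x,\qquad V''(x)\le Cx^{-\sigma-2}\ \text{ for large }x .
\end{equation}
In particular $V$ is convex and non-increasing. Consider $N$ bosons on a circle of length $L$, with Hamiltonian
\begin{equation}\label{eq:HN}
H_N=-\sum_{i=1}^N\partial_{x_i}^2+\sum_{1\le i<j\le N}\ \sum_{n\in\Z}V(|x_i-x_j+nL|).
\end{equation}
We take the Friedrichs extension from smooth symmetric functions supported away from coinciding points. In the limit $N,L\to\infty$ with $N/L\to\rho$, set
\begin{equation}\label{eq:f}
f(\rho,T)=-\lim\frac TL\log\tr e^{-H_N/T},\qquad e(\rho)=\lim\frac1L\inf{\rm spec}\,H_N .
\end{equation}
These limits exist and agree with those for Dirichlet boundary conditions, see Section \ref{sec:ordered}.

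\begin{theorem}\label{thm:main}
The function $e$ is twice continuously differentiable on $(0,\infty)$, and $e''>0$. For every $\rho>0$,
\begin{equation}\label{eq:main}
f(\rho,T)=e(\rho)-\frac{\pi T^2}{6c}+o(T^2)\quad\text{as }T\to0,\qquad\text{where } c=\sqrt{2\rho e''(\rho)}.
\end{equation}
\end{theorem}

We add three comments.

\begin{itemize}
\item[{\bf 1.}] The thermodynamic limit is taken first, and neither $\rho$ nor $V$ has to be small. The theorem applies to every positive multiple of $x^{-\alpha}$ with $\alpha>2$. This includes the dipolar gas ($\alpha=3$), for which Luttinger liquid behavior has been found numerically \cite{COPC}. It also applies to screened potentials such as $e^{-x}x^{-3}$, and to potentials of finite range such as $(x^{-1}-1)_+^3$. Since the particles cannot pass each other, the same result holds for spinless fermions.

\item[{\bf 2.}] Since $f$ is concave in $T$, \eqref{eq:main} may be differentiated, and the entropy density is $\pi T/(3c)+o(T)$. So the gas obeys the third law of thermodynamics, and a single branch of phonons accounts for all of its low temperature entropy. As in \cite{HHNST}, this describes the excitation spectrum through its level density. Here the description extends down to zero excitation energy per unit length.

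\item[{\bf 3.}] We do not prove \eqref{eq:Landau} for $d=3$. Our argument needs the potential energy to be convex in the ordered positions, which is special to one dimension. Penetrable particles and non-convex potentials are not covered either, and we obtain no rate for the remainder in \eqref{eq:main}.
\end{itemize}

The method of \cite{HHNST} localizes the gas to boxes and diagonalizes the Hamiltonian approximately. This produces errors that are independent of $T$. We instead compare the gas with itself at two temperatures, so that the ground state energy never has to be computed. In ordered coordinates the Feynman--Kac measure is a convex gradient model, and we use the tools developed for such models by Brascamp--Lieb \cite{BL}, Helffer--Sj\"ostrand \cite{HS}, Naddaf--Spencer \cite{NS}, Funaki--Spohn \cite{FSp} and Giacomin--Olla--Spohn \cite{GOS}. For uniformly convex lattice models, the analogue of the regularity $e\in C^2$ is due to Armstrong--Wu \cite{AW}; for degenerate potentials see Dario \cite{Dar}. Results of this type describe long waves. To obtain the free energy one must also show that nothing else carries entropy.

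\subsection{Outline of the proof}

{\bf General ideas.} We add a weak harmonic potential that acts only on waves with wave number at most $KT$, where $K$ is a large constant. The resulting change of the free energy is an integral of the two-point function of these waves. We compute it by homogenization, and it agrees with the change for free phonons. At full strength the added potential freezes out the phonons, and we show that the thermal free energy which is left is only $O(T^2/K^2)$. Varying an infrared regulator in this way is familiar from the physics literature \cite{Wet}.

\bigskip\noindent
{\bf Detailed setting.} Let $v=L/N$. Order the particles, put $x_{j+N}=x_j+L$, and write $x_j=jv+\phi_j$ with $N$-periodic displacements $\phi_j$. The gaps $g_j=x_{j+1}-x_j$ are positive. After the center of mass is removed, the Hamiltonian becomes
\[
H=-\Delta+U,\qquad U=\sum_{j=1}^N\sum_{r\ge1}V(x_{j+r}-x_j),
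\]
on the simplex $\{\sum_j\phi_j=0,\ g_j>0\}$, with Dirichlet boundary conditions. Let $F(b)=-b^{-1}\log\tr e^{-bH}$. It is convenient to work per particle, with
\[
\fe(v)=v\,e(1/v),\qquad \ff(v,b)=v\,f(1/v,1/b)=\lim_{N\to\infty}F(b)/N .
\]
Fix $v_0>0$ and let $\beta=1/T$. Throughout, $b$ is either $\beta$ or $2\beta$. We choose $N=N(\beta)\ge\beta^2$ so large that
\begin{equation}\label{eq:N}
|F(b)/N-\ff(v,b)|\le\beta^{-3}\qquad\text{for all }v\in[v_0/4,4v_0].
\end{equation}
This is possible because $F$ is convex in $v$ (Section \ref{sec:paths}).

For $k\in(2\pi/N)\Z\cap(-\pi,\pi]$ let $\hat\phi(k)=N^{-1/2}\sum_je^{-ikj}\phi_j$. Given $K\ge1$ and $0\le\mu\le K^2$, let $W$ be the Fourier multiplier $W(k)=\mu T^2\ind_{|k|\le KT}$, and define
\begin{equation}\label{eq:Hmu}
H_\mu=-\Delta+\cU,\qquad \cU=U+\tfrac12\beta^{-4}\sum_jg_j^2+\tfrac12\phi\cdot W\phi .
\end{equation}
The middle term is negligible and serves only to make $\cU$ strictly convex. We denote the free energy of $H_\mu$ by $F_\mu(b)$. For $k\ne0$ and $\omega\in(2\pi/b)\Z$, the two-point function is
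\[
G(k,\omega)=\int_0^be^{i\omega\tau}\,\frac{\tr\big(e^{-(b-\tau)H_\mu}\hat\phi(k)^*e^{-\tau H_\mu}\hat\phi(k)\big)}{\tr e^{-bH_\mu}}\,\dd\tau .
\]
It determines the dependence of the free energy on $\mu$ through
\begin{equation}\label{eq:flow}
\partial_\mu F_\mu(b)=\frac{T^2}{2b}\sum_{0<|k|\le KT}\ \sum_{\omega}G(k,\omega).
\end{equation}
Theorem \ref{thm:main} will follow from \eqref{eq:flow} and the next two results.

\begin{theorem}[Phonon propagator]\label{thm:G}
We have $\fe\in C^2(0,\infty)$ and $\fe''>0$. Fix $v=v_0$, $K\ge1$ and $0<\mu\le K^2$. Then, as $\beta\to\infty$,
\[
\big(\tfrac12\omega^2+\fe''(v)k^2+\mu T^2\big)\,G(k,\omega)\to1,
\]
uniformly for $0<|k|\le KT$ and bounded $\omega/T$.
\end{theorem}

\begin{proposition}[Entropy of the gapped gas]\label{prop:gapped}
There is a constant $C$, independent of $K$, such that for $v=v_0$ and $\beta\to\infty$
\[
0\le F_{K^2}(2\beta)-F_{K^2}(\beta)\le CNT^2\big(K^{-2}+o(1)\big).
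\]
\end{proposition}

\noindent
{\bf Degenerate convexity.} The function $V''$ is unbounded near zero and may vanish at large distances. At a given imaginary time most neighbors may not interact at all. We show that each pair of neighbors meets often enough for the kinetic energy to bridge the intervals in between. Averaging degenerate coefficients over time is an idea used for parabolic equations in \cite{MO,Dar}; we apply it in imaginary time.

\bigskip\noindent
{\bf The gapped gas.} A spectral gap of size $KT$ does not by itself give Proposition \ref{prop:gapped}, because it says nothing about the number of states above the gap. We bound the free energy difference by the mutual information between the configurations at imaginary times $0$ and $\beta/2$. This information is controlled by the distance between two coupled paths with independent initial configurations. An iteration over dyadic time scales bounds that distance without a logarithmic loss.

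\bigskip\noindent
{\bf Homogenization.} The two-point function and the second derivative $\partial_v^2F_\mu$ are both given by the Helffer--Sj\"ostrand operator. A single lemma relates mean stress to mean strain in both problems, with the same coefficient. This is why the phonon velocity equals the thermodynamic speed of sound.

\bigskip\noindent
{\bf Organization of the proof.} Section \ref{sec:prelim} introduces the path measures and the convexity tools. Section \ref{sec:apriori} contains the estimates on the gaps. Proposition \ref{prop:gapped} is proved in Section \ref{sec:gapped}. We construct the corrector in Section \ref{sec:corrector}, prove Theorem \ref{thm:G} in Section \ref{sec:G}, and deduce Theorem \ref{thm:main} in Section \ref{sec:final}.

\bigskip\noindent
{\bf Notation.} We may assume $\sigma\le\alpha$ and, after a change of the unit of length, $V(1)>0$. Constants $C$ and $C_p$, and those implicit in $\lesssim$, depend only on $V$, $v_0$ and the indicated exponent $p$. All estimates hold for $v\in[v_0/2,2v_0]$ and for $\beta$ large depending on $K$. The symbol $o(1)$ refers to $\beta\to\infty$. A bound by $C_pn^{-p}$ or $O(\beta^{-p})$ is meant for every $p$.

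\section{Preliminaries}\label{sec:prelim}

\subsection{Ordered Coordinates}\label{sec:ordered}

The potential $V$ is non-negative and tempered. So for Dirichlet boundary conditions the limits \eqref{eq:f} exist and are continuous in $\rho$, and $f(\rho,T)\to e(\rho)$ as $T\to0$ \cite{Rue}. The circle gives the same limits. For one inequality, use Dirichlet trial states on an interval of length $L-L^\gamma$ with $1/\sigma<\gamma<1$. For the other, order the particles, localize $x_1$ to one of $O(L)$ unit intervals by the IMS formula, and drop the interactions that cross from label $N$ to label $1$.

The potential in \eqref{eq:HN} differs from $U$ by the constant $N\sum_{n\ge1}V(nL)$, which tends to zero. The kinetic energy is that of $H$ plus $P^2/N$, where $P$ is the total momentum. Bose symmetry means invariance under $\phi_j\mapsto\phi_{j+1}+v$. For each joint eigenfunction of $H$ and the cyclic shift, it restricts $P$ to one coset of $(2\pi/v)\Z$. The sum of $e^{-bP^2/N}$ over a coset lies between $e^{-O(1/N)}$ and $O(\sqrt N)$. Hence $F(b)/N\to\ff(v,b)$, as claimed in the introduction.

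\subsection{Path Measures}\label{sec:paths}

We discretize imaginary time with a mesh $\eps$ such that $\beta/\eps$ is a power of two. Points of the torus $(\Z/N\Z)\times(\eps\Z/b\Z)$ are denoted by $z=(j,\tau)$. We write $\int\dd\tau$ for $\eps\sum_\tau$, and $\int_\tau^{\tau'}$ for the part of this sum over $[\tau,\tau')$. Let $\partial$ be the forward difference quotient in $\tau$. Let $(\nabla_r\xi)_j=\xi_{j+r}-\xi_j$ and $\nabla=\nabla_1$.

For $\mu>0$ we restore the center of mass, which is an independent harmonic oscillator because $W(0)>0$. Let $\PP$ be the probability measure with density proportional to $e^{-S}$ on the open convex set where all gaps are positive, with
\[
S(\phi)=\int\dd\tau\,\Big(\tfrac14\sum_j(\partial\phi_j)^2+\cU(\phi(\tau))\Big).
\]
It is invariant under translations of the torus and under $\tau\mapsto-\tau$, and $\E\phi=0$. Its partition function is $\tr(e^{-\eps\cU/2}e^{\eps\Delta}e^{-\eps\cU/2})^{b/\eps}$. We denote by $F^\eps_\mu(b)$ the corresponding free energy with the contribution of the center of mass removed. For $\psi(j,\tau)=e^{i(kj+\omega\tau)}$ we put
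\[
G^\eps(k,\omega)=\frac1{Nb}\,\E\Big|\int\dd\tau\sum_j\overline\psi\phi\Big|^2 .
\]

The action is jointly convex in $(v,\phi)$. Marginals of log-concave functions are log-concave by Pr\'ekopa's theorem (see \cite{BL}), so $F_\mu^\eps$ is convex in $v$. The Feynman--Kac formula and dominated convergence give $F^\eps_\mu\to F_\mu$ and $G^\eps\to G$ as $\eps\to0$. The first convergence is locally uniform in $v$ by convexity. The same applies to $H$ and $H_0$ if the center of mass is left out. \emph{From now on $\eps$ is taken sufficiently small, depending on $\beta$, $K$ and $\mu$.}

For random fields on the torus we use the scalar product
\[
\la\xi,\xi'\ra=\frac1{Nb}\,\E\int\dd\tau\sum_j\overline\xi\xi'
\]
and the associated norms $\|\cdot\|_p$. Put $V_1(x)=V(x)+\frac12\beta^{-4}x^2$ and $V_r=V$ for $r\ge2$, and let $a_r=V_r''(\nabla_rx)\ge0$. On each time slice define a symmetric matrix $\sa$, with non-negative entries, by
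\[
\eta\cdot\sa\eta=\sum_j\sum_{r\ge1}a_r(j)\,(\eta_j+\dots+\eta_{j+r-1})^2 .
\]
Gradients $D$ and Hessians in path space refer to the Euclidean structure $\int\dd\tau\sum_j$. Then
\[
S''=\tfrac12\partial^*\partial+\nabla^*\sa\nabla+W,\qquad \nabla^*\sa\nabla=\sum_r\nabla_r^*a_r\nabla_r .
\]
In particular, with $\eta=\nabla\xi$,
\begin{equation}\label{eq:Hess}
S''(\xi,\xi)\ge\int\dd\tau\sum_j\Big(\tfrac18(\partial\eta)^2+V_1''(g)\eta^2\Big).
\end{equation}

\subsection{Consequences of Convexity}

For a real $C^1$ function $X$ of $\phi$ let $\Gamma(X)=\sup_\xi(D_\xi X)^2/S''(\xi,\xi)$. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that $\Var X\le\E\,\Gamma(X)$. Applying it to $|X-\E X|^{p/2}$ for $p=4,8,\dots$ gives, by induction,
\begin{equation}\label{eq:BL}
\|X-\E X\|_p\le C_p\|\Gamma(X)^{1/2}\|_p,\qquad p=2,4,8,\dots
\end{equation}

We also use the Langevin dynamics $\dd\phi=-DS\,\dd t+\sqrt2\,\dd B$, where $B$ is a standard Brownian motion in path space. The auxiliary time $t$ should not be confused with $\tau$. Near the boundary of the domain, $\tr S''=O(S^{1+2/\alpha})$, while $|DS|$ is at least of order $S$ by convexity. Since $\alpha>2$, the action is a Lyapunov function and the boundary is never reached. By strict convexity there is a unique stationary solution. It is a function of the noise and has law $\PP$. The same holds when some time slices are frozen.

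Let $\cL\ge0$ be minus the generator of this dynamics, acting on each component of a random field. Let $\cH=\cL+S''$, defined as a form sum. The Helffer--Sj\"ostrand formula \cite{HS,NS,GOS} states that $\Var X=Nb\,\la DX,\cH^{-1}DX\ra$. In particular
\begin{equation}\label{eq:HS}
G^\eps(k,\omega)=\la\psi,\cH^{-1}\psi\ra,\qquad
\frac1N\partial_v^2F^\eps_\mu=\la1,\sa1\ra-\la\nabla^*\sa1,\cH^{-1}\nabla^*\sa1\ra .
\end{equation}

\begin{lemma}\label{lem:F}
We have $0\le F_0(b)-F(b)\lesssim N\beta^{-4}$. Moreover $F^\eps_\mu(b)/N=\fe(v)+o(1)$, uniformly for $0<\mu\le K^2$ and $v\in[v_0/4,4v_0]$.
\end{lemma}

\begin{proof}
In the Gibbs state of $H$, each gap is positive, has mean $v$, and has a log-concave law. Its second moment is therefore at most $2v^2$, and the first claim follows from the Gibbs variational principle.

The Brascamp--Lieb inequality gives $G\lesssim(\omega^2+\beta^{-4}k^2+\mu T^2)^{-1}$ for $|k|\le KT$. Inserting this in \eqref{eq:flow}, we find $0\le F_\mu-F_0\le C(K)NT^2\log\beta$. The second claim now follows from \eqref{eq:N} and from $\ff(\cdot,b)\to\fe$, which is locally uniform by convexity.
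\end{proof}

\section{A-Priori Estimates for the Gaps}\label{sec:apriori}

In this section $0<\mu\le K^2$, and the constants do not depend on $\mu$ or $K$.

\subsection{Moments}

\begin{lemma}\label{lem:moments}
For every $p\ge1$ we have $\E g^p+\E g^{-p}\le C_p$. There is $y>0$, depending only on $V$ and $v_0$, such that $V(y)>0$ and $\PP(g\le y)\gtrsim1$.
\end{lemma}

We will combine the lemma with the following consequence of \eqref{eq:V} and Jensen's inequality:
\begin{equation}\label{eq:ar}
r^{2+\sigma}a_r(j)+r^{1+\sigma}|V'((\nabla_rx)_j)|\lesssim\frac1r\sum_{i=j}^{j+r-1}\big(1+g_i^{-\alpha-2}\big).
\end{equation}

\begin{proof}
The positive moments are bounded because $g$ is positive and log-concave with mean $v$.

The function $\fe$ is convex and tends to zero as $v\to\infty$. It is bounded below by the free fermion energy $\pi^2/(3v^2)$. Hence it is strictly decreasing. By Lemma \ref{lem:F} and convexity, the pressure
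\begin{equation}\label{eq:pressure}
-\frac1N\partial_vF^\eps_\mu=\sum_{r\ge1}r\,\E|V'(\nabla_rx)|-\beta^{-4}v
\end{equation}
lies between two positive constants. The upper bound implies $\E g^{-\alpha}\le C$.

Let $h_0(g)=(g^{-\alpha/2}-1)_+^2$ and $A=\int_0^1h_0(g_0(\tau))\dd\tau$. The function $h_0$ is convex, and $(h_0')^2\lesssim h_0V''$. By \eqref{eq:Hess} and the Cauchy--Schwarz inequality, $\Gamma(A)\lesssim A$, so that $\Gamma(\sqrt{1+A})\le C$. Since $\E A\le C$, \eqref{eq:BL} shows that all moments of $A$ are bounded.

For small $u>0$, let $\bar g$ be the average of $g_0(\tau)$ over $0\le\tau<\delta$, where $\delta=u^{1+\alpha/2}$. The variable $\bar g-g_0(0)$ is centered, and $\Gamma(\bar g-g_0(0))\lesssim\delta$ by \eqref{eq:Hess}. Jensen's inequality gives $A\ge\delta h_0(\bar g)$. Therefore
\[
\PP(g_0(0)<u)\le\PP\big(\bar g-g_0(0)>u\big)+\PP\big(A\ge\delta h_0(2u)\big)\le C_p\,u^{(\alpha/2-1)p}.
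\]
As $\alpha>2$, all negative moments are bounded.

Now \eqref{eq:ar} shows that the terms with $r>r_0$ in \eqref{eq:pressure} add up to $O(r_0^{1-\sigma})$. In the other terms we use $|V'(\nabla_rx)|\le|V'(g)|$. The lower bound on the pressure thus gives $\E|V'(g)|\gtrsim1$. Since $\E|V'(g)|^2\le C$, the variable $|V'(g)|$ exceeds a positive constant with probability $\gtrsim1$. This proves the last claim, because $|V'|$ is non-increasing.
\end{proof}

\subsection{Waiting Times and Coercivity}

Choose $y<y_1<y_2$ with $V(y_2)>0$, so that $V''\gtrsim1$ on $(0,y_2]$. Let $h(g)$ be a small multiple of $(y_1-g)_+^2$, chosen such that $h\le\min(1,V'')$. Put $R=\lfloor\beta^{1/10}\rfloor$ and
\[
A_n(j,\tau)=\int_\tau^{\tau+n}h(g_j(\tau'))\dd\tau' .
\]
The \emph{waiting time} $n(z)$ is the smallest $n\in\{1,2,4,\dots\}$ with $n\le R$ and $A_n(z)\ge1$. If there is none, we put $n(z)=\beta$. We define the weight $\Theta$ and two averaging operators by
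\[
\Theta=n^8+\sa1,\qquad (M_\ell\xi)_j=\frac1{2\ell+1}\sum_{|i-j|\le\ell}\xi_i,\qquad
(\cK\xi)(\tau)=\sum_{\substack{m\le R\\ m\text{ dyadic}}}m^{-2}\int_\tau^{\tau+m}\xi .
\]
Call a non-negative field $X$ with translation invariant law \emph{self-averaging} if, for some $C$,
\[
\|X\|_p\le C_p\quad\text{and}\quad\|(M_\ell X-C)_+\|_p\le C_p\ell^{-p}\qquad\text{for all }p\ge1,\ 1\le\ell\le\beta .
\]
This property is preserved by sums, by domination, and by convolution with summable deterministic kernels.

\begin{lemma}\label{lem:coercive}
The fields $g^2$ and $\Theta$ are self-averaging. Moreover:
\begin{itemize}
\item[(a)] As matrices, $\sa\le\Theta$. For every field $\eta$,
\begin{equation}\label{eq:coercive}
\|\eta\|_{3/2}^2\lesssim\|\Theta^{-1/2}\eta\|_2^2\lesssim\la\eta,\sa\eta\ra+\|\partial\eta\|_2^2 .
\end{equation}
\item[(b)] Let $g'$ be any positive field. Put $\eta=g-g'$ and $\fd=\eta\,(V'(g)-V'(g'))+(\partial\eta)^2$. If $n=n(z)\le R$, then
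\begin{equation}\label{eq:secant}
\eta(z)^2\lesssim\int_\tau^{\tau+n}(1+g_j')\int_\tau^{\tau+n}\fd_j\lesssim\Theta'(z)\,\cK\fd(z),\qquad\Theta':=n^8+\cK(1+g')^2 .
\end{equation}
\item[(c)] For $|z-z'|\le\beta$ we have $\E|\phi(z)-\phi(z')|^2\lesssim|z-z'|$. For $|\omega|\le\pi/\eps$,
\begin{equation}\label{eq:IR}
G^\eps(k,\omega)\lesssim\big(\omega^2+k^2+W(k)\big)^{-1}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Moments of the waiting time.} Since $(h')^2\lesssim hV''$, we have $\Gamma(\sqrt{1+A_m})\le C$, uniformly in $m\le R$. Lemma \ref{lem:moments} gives $\E A_m\gtrsim m$. By \eqref{eq:BL}, it follows that $\PP(A_m\le2)\le C_pm^{-p}$. Since $R$ is a power of $\beta$, all moments of $n(z)$ are bounded.

\emph{Pointwise inequalities.} Suppose that $n=n(z)\le R$. Compare $\eta(z)$ with $\eta(j,\tau')$, and average over $\tau'\in[\tau,\tau+n)$ with weight $h/A_n\le h$. This gives
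\begin{equation}\label{eq:window}
|\eta(z)|\le\int_\tau^{\tau+n}\big(h(g_j)|\eta_j|+|\partial\eta_j|\big).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:pointwise}
|\eta|^2\lesssim n^8\,\cK\big(V_1''(g)|\eta|^2+|\partial\eta|^2\big).
\end{equation}
This also holds where $n(z)=\beta$, by the Sobolev inequality on a unit interval and $V_1''\ge\beta^{-4}$. Summing \eqref{eq:pointwise} over the torus gives the second inequality in \eqref{eq:coercive}. The first is H\"older's inequality, since $\Theta$ has bounded moments by \eqref{eq:ar}. A symmetric matrix with non-negative entries is bounded by the diagonal matrix of its row sums, so $\sa\le\Theta$. This proves (a).

For (b), let $g\le y_1$. Since $V''\gtrsim1$ on $(0,y_2]$,
\[
\eta\,(V'(g)-V'(g'))\gtrsim\min(\eta^2,|\eta|)\gtrsim\frac{\eta^2}{1+g'} .
\]
The first inequality in \eqref{eq:secant} now follows from \eqref{eq:window} and the Cauchy--Schwarz inequality. For the second, use $\int_\tau^{\tau+n}\fd\le n^2\cK\fd$ and $n^2\int_\tau^{\tau+n}(1+g')\le n^8+n^{-4}\big(\int_\tau^{\tau+n}(1+g')\big)^2$.

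\emph{Self-averaging.} By \eqref{eq:Hess} and \eqref{eq:pointwise}, $\sum_jn(j,\tau)^{-8}(\nabla\xi)(j,\tau)^2\lesssim S''(\xi,\xi)$ for each $\tau$. For $q\in\{1,2,-\alpha-2\}$, \eqref{eq:BL} and Lemma \ref{lem:moments} therefore give
\begin{equation}\label{eq:LLN}
\|M_\ell g^q-\E g^q\|_p\le C_p\ell^{-1/2}.
\end{equation}
As $(s-1)_+\le|s|^m$ for all $m\ge1$, these fields are self-averaging. So is $\sa1$, because \eqref{eq:ar} implies $(\sa1)_j\lesssim\sum_i(1+|i-j|)^{-\sigma}(1+g_i^{-\alpha-2})$.

Let $u$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\[
n^8\le1+\sum_{\substack{m\le\ell^{1/20}\\ m\text{ dyadic}}}(2m)^8u(A_m)+n^8\ind_{n>\ell^{1/20}} .
\]
The last term has $L^p$ norm at most $C_p\ell^{-p}$. The sum has bounded mean. Since $\Gamma(M_\ell u(A_m))\lesssim1/\ell$, its average $M_\ell$ deviates from that mean by at most $C_p\ell^{8/20-1/2}$ in $L^p$. Hence $n^8$ is self-averaging.

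\emph{Proof of (c).} Increments of $\phi$ in $j$ are sums of $g-v$, which are estimated as in \eqref{eq:LLN}. Increments in $\tau$ are estimated by \eqref{eq:BL} and $S''\ge\frac12\partial^*\partial$. Next, $S''\ge\frac12\partial^*\partial+W$ gives $G^\eps\lesssim(\omega^2+W(k))^{-1}$. Finally, $\sum_j\overline\psi\phi=(e^{ik}-1)^{-1}\sum_j\overline\psi\nabla\phi$. So \eqref{eq:BL} and \eqref{eq:pointwise} give $G^\eps\lesssim k^{-2}\,\E\Theta$.
\end{proof}

\section{The Entropy of the Gapped Gas}\label{sec:gapped}

Here we prove Proposition \ref{prop:gapped}. Thus $\mu=K^2$, and $\PP$ is the path measure with $b=\beta$. We write $\KL$ for the relative entropy, and $\mathcal I$ for the mutual information between $\phi(0)$ and $\phi(\beta/2)$.

We couple two paths as follows. Sample $\phi(0)$ and $\phi'(0)$ independently from the marginal of $\PP$. Freeze these slices, and run the two stationary Langevin dynamics with the same noise on all other slices, as in \cite{FSp}. Each of $\phi$ and $\phi'$ then has law $\PP$. Put $\delta=\phi-\phi'$ and
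\[
Y(\tau)=\E\,\delta_j(\tau)^2,\qquad0\le\tau\le\beta .
\]
This does not depend on $j$, and $Y(\tau)=Y(\beta-\tau)$. The proposition follows from three lemmata.

\begin{lemma}\label{lem:info}
We have $F^\eps_\mu(2\beta)-F^\eps_\mu(\beta)\le T\,\mathcal I$.
\end{lemma}

\begin{lemma}\label{lem:Harnack}
We have $\mathcal I\le2NT\,Y(\beta/4)$.
\end{lemma}

\begin{lemma}\label{lem:Y}
We have $Y(\beta/4)\le CK^{-2}+o(1)$.
\end{lemma}

Lemma \ref{lem:Harnack} is a version of Wang's log-Harnack inequality \cite{Wang}. Its proof and that of Lemma \ref{lem:Y} start from the same identity. Suppose two jointly stationary Langevin processes have the same noise on the slice $\tau$. Their difference $\delta(\tau)\in\R^N$ is then differentiable in $t$, and $\frac{\dd}{\dd t}\E|\delta(\tau)|^2=0$ reads
\begin{equation}\label{eq:coupling}
\frac1{2\eps^2}\E\,\delta(\tau)\cdot\big(\delta(\tau+\eps)+\delta(\tau-\eps)-2\delta(\tau)\big)
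=\E\,\delta(\tau)\cdot\big(D\cU(\phi(\tau))-D\cU(\phi'(\tau))\big)\ge0 .
\end{equation}

\subsection{Reduction to the Coupling}

\begin{proof}[Proof of Lemma \ref{lem:info}]
Let $q(x,y)$ be the symmetric transfer kernel for time $\beta/2$, including the center of mass. Write $Z(\beta)=\tr q^2$ and $Z(2\beta)=\tr q^4$. The pair $(\phi(0),\phi(\beta/2))$ has density $\nu(x,y)=q(x,y)^2/Z(\beta)$. Call its marginal $m$. By the variational principle and Jensen's inequality,
\[
Z(2\beta)^{1/4}\ge\|q\|\ge\iint\sqrt{m(x)m(y)}\,q(x,y)=\sqrt{Z(\beta)}\iint\nu\,\sqrt{\frac{m\otimes m}\nu}\ge\sqrt{Z(\beta)}\,e^{-\mathcal I/2}.
\]
Hence $\log Z(\beta)-\frac12\log Z(2\beta)\le\mathcal I$. The center of mass contributes a non-negative amount to the left side and can be dropped.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Harnack}]
Now let $q$ be the transfer kernel for time $s=\beta/4$. We first claim that
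\begin{equation}\label{eq:score}
|D_x\log q(y,x)-D_x\log q(y',x)|\le\frac{|y-y'|}{2s}.
\end{equation}
Couple the bridges from $y$ and from $y'$ to $x$ by using the same noise, and let $\tilde\delta$ be their difference. Differentiating the last Gaussian factor in $q$ shows that the left side of \eqref{eq:score} equals $|\E\tilde\delta(s-\eps)|/(2\eps)$. By \eqref{eq:coupling} and the Cauchy--Schwarz inequality, the function $\tau\mapsto(\E|\tilde\delta(\tau)|^2)^{1/2}$ is convex. It equals $|y-y'|$ at $0$ and vanishes at $s$. So at $s-\eps$ it is at most $\eps|y-y'|/s$, which proves \eqref{eq:score}.

Given $y=(y_1,y_2)=(\phi(\beta/4),\phi(3\beta/4))$, the slice $\phi(\beta/2)$ has density $\pi_y(x)\propto q(y_1,x)q(y_2,x)$. By Pr\'ekopa's theorem, $q(y_i,x)$ is $e^{-|y_i-x|^2/(4s)}$ times a log-concave function. Thus the Hessian of $-\log\pi_{y'}$ is at least $1/s$. The Bakry--\'Emery inequality \cite{BE} and \eqref{eq:score} give
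\[
\KL(\pi_y\|\pi_{y'})\le\frac s2\int\Big|D\log\frac{\pi_y}{\pi_{y'}}\Big|^2\pi_y\le\frac{|y_1-y_1'|^2+|y_2-y_2'|^2}\beta .
\]
Relative entropy is jointly convex. Since $\phi(0)$ and $\phi'(0)$ are independent, $\mathcal I$ is at most the mean relative entropy between the law of $\phi(\beta/2)$ given $\phi(0)$ and the law of $\phi'(\beta/2)$ given $\phi'(0)$. These laws are mixtures of the $\pi_y$ and of the $\pi_{y'}$. Using convexity once more, we obtain $\mathcal I\le\E\KL(\pi_y\|\pi_{y'})\le2NY(\beta/4)/\beta$.
\end{proof}

\subsection{Decay of the Coupling Distance}

\begin{proof}[Proof of Lemma \ref{lem:Y}]
Let $\eta=\nabla\delta=g-g'$, and let $\fd$ and $\Theta'$ be as in Lemma \ref{lem:coercive}(b). The field $\Theta'$ is self-averaging. In this proof $\|\cdot\|$ denotes the $L^2$ norm on a single time slice, and $P_{\le\Lambda}$ and $P_{>\Lambda}$ are the Fourier projections in $j$. By \eqref{eq:coupling}, the discrete second derivative of $Y$ satisfies
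\begin{equation}\label{eq:Y2}
Y''(\tau)\gtrsim\E\,\fd_j(\tau)+(KT)^2\|P_{\le KT}\delta(\tau)\|^2,\qquad0<\tau<\beta .
\end{equation}
So $Y$ is convex, and by symmetry it is non-increasing on $[0,\beta/2]$. Let $\tau$ be of the form $2^{-i}\beta$ with $\beta^{2/3}\le\tau\le\beta/8$. Convexity gives $\int_\tau^{3\tau}Y''\le2Y(\tau/2)/\tau$. Put $\eta_*=\eta\ind_{n\le R}$. Since $\cK$ has range at most $R\le\tau$, \eqref{eq:secant} and \eqref{eq:Y2} show that there is a slice $\tau'\in[\tau,2\tau]$ on which
\begin{equation}\label{eq:slice}
\|\Theta'^{-1/2}\eta_*\|^2+(KT)^2\|P_{\le KT}\delta\|^2\lesssim\tau^{-2}Y(\tau/2).
\end{equation}

We next remove the weight. Since $\eta$, $n$ and $\Theta'$ have bounded moments,
\[
\|\eta-\eta_*\|=O(\beta^{-p}),\qquad\|\eta_*\|^2\le R\,\|\Theta'^{-1/2}\eta_*\|^2+O(\beta^{-p}).
\]
Moreover $(M_R\eta_*)^2\le M_R\Theta'\cdot M_R(\eta_*^2/\Theta')$. Since $\Theta'$ is self-averaging, this gives
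\[
\|M_R\eta_*\|^2\lesssim\|\Theta'^{-1/2}\eta_*\|^2+O(\beta^{-p}).
\]
Writing $\delta=(1-M_R)\delta+M_R\delta$, we have $\|P_{>\Lambda}\delta\|\lesssim R\|\eta\|+\Lambda^{-1}\|M_R\eta\|$. For $T\le\Lambda\le R^{-3/2}$ we conclude that, on the slice $\tau'$,
\begin{equation}\label{eq:high}
\|P_{>\Lambda}\delta\|^2\le C(\Lambda\tau)^{-2}Y(\tau/2)+O(\beta^{-p}).
\end{equation}

For the low modes we first use the equilibrium bound \eqref{eq:IR} for each path separately. For $\Lambda\ge KT$ it gives
\begin{equation}\label{eq:low}
\|P_{\le\Lambda}\delta\|^2\lesssim\frac1N\sum_{|k|\le\Lambda}\frac1{|k|+KT}\lesssim1+\log\frac\Lambda{KT}.
\end{equation}
In particular $Y\lesssim\log\beta$ everywhere. Take $\Lambda=\max(KT,C_0/\tau)$ with a large constant $C_0$. Since $Y(2\tau)\le Y(\tau')$, \eqref{eq:high} and \eqref{eq:low} yield
\[
Y(2\tau)\le\tfrac12Y(\tau/2)+C\log(\beta/\tau).
\]
We iterate this along $\tau=\beta/32,\beta/128,\dots$, down to $\tau$ of order $\beta^{2/3}$. The result is $Y(\beta/16)\le C+C\beta^{-1/6}\log\beta\le C$.

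Finally take $\tau=\beta/8$ and $\Lambda=KT$, and estimate the low modes by \eqref{eq:slice} instead of \eqref{eq:low}. This gives $Y(\beta/4)\lesssim K^{-2}Y(\beta/16)+O(\beta^{-p})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gapped}]
The lower bound holds because the free energy decreases with the temperature. For the upper bound, combine Lemmata \ref{lem:info}--\ref{lem:Y} and let $\eps\to0$.
\end{proof}

\section{The Corrector}\label{sec:corrector}

In this section and the next, $K$ and $\mu>0$ are fixed. Let $\cH_0=\cL+\frac12\partial^*\partial+\nabla^*\sa\nabla$. For $0<\lambda\le1$ we define the corrector, its flux and the mean flux by
\begin{equation}\label{eq:chi}
(\lambda+\cH_0)\chi_\lambda=-\nabla^*\sa1,\qquad J_\lambda=\sa(1+\nabla\chi_\lambda),\qquad\kappa(\lambda)=\la1,J_\lambda\ra .
\end{equation}
The fields $\chi_\lambda$ and $J_\lambda$ are covariant under translations of the torus. We need the following two lemmata.

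\begin{lemma}\label{lem:chi}
For $0<\lambda\le\lambda_0\le1$ we have $C^{-1}\le\kappa(\lambda)\le\kappa(\lambda_0)\le C$ and
\begin{equation}\label{eq:chibounds}
\|\chi_\lambda\|_2\le C\lambda^{-1/2},\qquad\|\chi_\lambda\|_p+\|J_\lambda\|_p\le C_p\lambda^{-1}.
\end{equation}
If $X$ is $\nabla(\chi_\lambda-\chi_{\lambda_0})$ or $J_\lambda-J_{\lambda_0}$, then for $1\le\ell\le\beta/2$
\begin{equation}\label{eq:Cauchy}
\|\Theta^{1/2}M_\ell X\|_2^2\le C\big(\kappa(\lambda_0)-\kappa(\lambda)\big)+C_p\ell^{-p}\lambda^{-2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:ergodic}
Fix $\lambda>0$ and consider a sequence of systems with $\beta\to\infty$.
\begin{itemize}
\item[(a)] We have $\lim_{\ell\to\infty}\limsup_{\beta\to\infty}\|M_\ell J_\lambda-\kappa(\lambda)\|_4=0$.
\item[(b)] Replacing $v$ by $v'=v+o(1)$ changes $\kappa(\lambda)$ by $o(1)$.
\end{itemize}
\end{lemma}

Both proofs use the Feynman--Kac representation of the resolvent in \eqref{eq:chi}. Along the stationary Langevin trajectory put $A(t)=\frac12\partial^*\partial+\nabla^*\sa(t)\nabla$. Let $\mathcal R(t,t')$ solve $\partial_{t'}\mathcal R=-\mathcal RA(t')$ with $\mathcal R(t,t)=1$, and set
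\[
\chi^\sharp(t)=-\int_t^\infty e^{-\lambda(t'-t)}\mathcal R(t,t')\,\nabla^*\sa(t')1\,\dd t',\qquad J^\sharp=\sa(1+\nabla\chi^\sharp).
\]
Then $\chi_\lambda$ and $J_\lambda$ are the conditional expectations of $\chi^\sharp$ and $J^\sharp$ at $t=0$, given the configuration at $t=0$. Also
\begin{equation}\label{eq:sharp}
(-\partial_t+\lambda+A)\chi^\sharp=-\sum_r\nabla_r^*(ra_r).
\end{equation}

\subsection{Energy Estimates}

\begin{proof}[Proof of Lemma \ref{lem:chi}]
Each $-A(t)$ is a symmetric Markov generator. Hence $\mathcal R$ is doubly stochastic and contracts every $\ell^p$ norm. It follows that $\|\chi^\sharp\|_p\le C_p/\lambda$. Together with \eqref{eq:ar}, this gives the second bound in \eqref{eq:chibounds}, and the same bound for $J^\sharp$.

The field $\chi_\lambda$ minimizes the quadratic functional
\[
\la1+\nabla\chi,\sa(1+\nabla\chi)\ra+\big\la\chi,(\lambda+\cL+\tfrac12\partial^*\partial)\chi\big\ra,
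\]
and the minimum is $\kappa(\lambda)$. So $\kappa$ is non-decreasing, and $\lambda\|\chi_\lambda\|_2^2\le\kappa(\lambda)\le\la1,\sa1\ra\le C$. Since $1+\nabla\chi_\lambda$ has mean one, \eqref{eq:coercive} gives $\kappa(\lambda)\gtrsim1$. Inserting $\chi_{\lambda_0}$ in the functional shows that
\[
\la\chi_\lambda-\chi_{\lambda_0},\cH_0(\chi_\lambda-\chi_{\lambda_0})\ra\le\kappa(\lambda_0)-\kappa(\lambda).
\]
By Lemma \ref{lem:coercive}(a), $\|\Theta^{-1/2}X\|_2^2\lesssim\kappa(\lambda_0)-\kappa(\lambda)$ for both choices of $X$. Finally, $(M_\ell X)^2\le M_\ell\Theta\cdot M_\ell(X^2/\Theta)$, so that
\[
\|\Theta^{1/2}M_\ell X\|_2^2\le\big\la M_\ell(\Theta M_\ell\Theta),X^2/\Theta\big\ra\le4\big\la(M_{2\ell}\Theta)^2,X^2/\Theta\big\ra .
\]
This implies \eqref{eq:Cauchy}, because $\Theta\ge1$ is self-averaging and $\|X\|_4\lesssim1/\lambda$.
\end{proof}

\subsection{Local Dependence on the Noise}

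\begin{proof}[Proof of Lemma \ref{lem:ergodic}]
Let $Q_\ell=\{|j|\le\ell,\ |\tau|\le\ell\}$. Consider the stationary Langevin processes for $v$ and for $v'=v+o(1)$. Drive them by noises that agree on $Q_{5\ell}$ and are independent elsewhere. Primes refer to the second process. We call a quantity \emph{small} if it tends to zero when first $\beta\to\infty$ and then $\ell\to\infty$. We will show that
\begin{equation}\label{eq:local}
\min_{z\in Q_\ell}\E|J^\sharp(z)-J'^\sharp(z)|^2\quad\text{is small}.
\end{equation}

This proves the lemma. Part (b) follows by taking expectations. For (a) take $v'=v$. By \eqref{eq:local} and translation invariance, $J^\sharp(0)$ is within a small $L^2$ distance of its conditional expectation given the noise in $Q_{6\ell}$. Translates of this approximation by more than $12\ell$ are independent. Hence $\|M_{\ell'}J^\sharp-\kappa(\lambda)\|_2$ is at most a small quantity plus $C\lambda^{-1}(\ell/\ell')^{1/2}$. The same bound holds for the conditional expectation $J_\lambda$, and \eqref{eq:chibounds} allows us to pass from $L^2$ to $L^4$.

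To prove \eqref{eq:local} we use cutoffs $0\le\theta\le1$ with Lipschitz constant $O(1/\ell)$, supported in $Q_{5\ell}$. For a real field $\xi$ we have
\begin{align}
\partial(\theta^2\xi)\,\partial\xi&=(\partial(\theta\xi))^2-\xi(\tau)\xi(\tau+\eps)(\partial\theta)^2,\label{eq:IMS1}\\
\nabla_r(\theta^2\xi)&=\theta_{\min}^2\nabla_r\xi+\xi_{\max}\nabla_r\theta^2 .\label{eq:IMS2}
\end{align}
Here $\theta_{\min}$ is the smaller of $\theta_j$ and $\theta_{j+r}$, and $\xi_{\max}$ is the value of $\xi$ at the endpoint where $\theta$ is larger. Note that $\int\dd\tau\sum_{j\in\Z}|\nabla_r\theta^2|\lesssim r\ell$.

\smallskip
\emph{Step 1: the gaps are close.} Let $\theta=1$ on $Q_{4\ell}$. Let $\xi$ be $x-x'$ minus its average with weight $\theta^2$. By Lemma \ref{lem:coercive}(c), $\E\xi(z)^2\lesssim\ell+o(1)$ on $Q_{5\ell}$. The noise cancels there, so stationarity gives $\E\int\dd\tau\sum_j\theta^2\xi\,\partial_t(x-x')=0$. That is,
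\[
\E\int\dd\tau\sum_j\Big[\tfrac12\partial(\theta^2\xi)\partial\xi+\sum_r\nabla_r(\theta^2\xi)\big(V_r'(\nabla_rx)-V_r'(\nabla_rx')\big)+\theta^2\xi\,W(\phi-\phi')\Big]=0 .
\]
The last term is $o(1)$, since $\|W\phi\|_2\to0$ by \eqref{eq:IR}. Insert \eqref{eq:IMS1} and \eqref{eq:IMS2}. The first terms on their right sides contribute non-negatively, by convexity of $V_r$. The second terms contribute $O(\ell)$ and, by \eqref{eq:ar}, $O(\ell^{3/2})$. Therefore the average of $\E\fd$ over $Q_{4\ell-1}$ is small, with $\fd$ as in Lemma \ref{lem:coercive}(b).

The waiting time has bounded moments. So the first inequality in \eqref{eq:secant} shows that $g-g'$ is small in probability at a uniformly chosen point of $Q_{3\ell}$. We use the continuity of $V''$, Lemma \ref{lem:moments} and \eqref{eq:ar} to conclude that
\begin{equation}\label{eq:aclose}
\sum_rr^2\,\ell^{-2}\int\dd\tau\sum_{j}\big(\ind_{Q_{2\ell}}(j,\tau)+\ind_{Q_{2\ell}}(j+r,\tau)\big)\big(\E|a_r(j,\tau)-a_r'(j,\tau)|^4\big)^{1/4}
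\end{equation}
is small. Indeed, each term of the sum over $r$ is small and is bounded by $Cr^{-\sigma}$.

\smallskip
\emph{Step 2: the correctors are close.} Now let $\theta$ equal $1$ on $Q_\ell$ and vanish outside $Q_{2\ell}$, and let $\xi=\chi^\sharp-\chi'^\sharp$. Subtract the two equations \eqref{eq:sharp} and test with $\theta^2\xi$. By stationarity,
\[
\E\int\dd\tau\sum_j\Big[\lambda\theta^2\xi^2+\tfrac12\partial(\theta^2\xi)\partial\xi+\sum_r\nabla_r(\theta^2\xi)\Big(a_r\nabla_r\xi+(a_r-a_r')(r+\nabla_r\chi'^\sharp)\Big)\Big]=0 .
\]
The $L^p$ norms of $\xi$ and $\chi'^\sharp$ are at most $C_p/\lambda$. By \eqref{eq:IMS1} and \eqref{eq:IMS2}, the term with $\partial$ and the term with $a_r\nabla_r\xi$ are bounded below by $-C\lambda^{-2}\ell$. By \eqref{eq:aclose}, the term with $a_r-a_r'$ is $\ell^2$ times a small quantity. Hence the average of $\E\xi^2$ over $Q_\ell$ is small.

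Finally, $J^\sharp-J'^\sharp=(\sa-\sa')(1+\nabla\chi'^\sharp)+\sa\nabla\xi$. The terms with $r>r_0$ contribute $O(\lambda^{-1}r_0^{1-\sigma})$ in $L^2$. The others are small in $L^2$ on average over $Q_{\ell/2}$. This proves \eqref{eq:local}.
\end{proof}

\section{Proof of Theorem \ref{thm:G}}\label{sec:G}

Take any sequence of systems with $\beta\to\infty$ and $v=v_0$. By Lemma \ref{lem:chi} we can pass to a subsequence along which $\kappa(\lambda)$ converges for every $\lambda\in\{\ell^{-5}:\ell\in\mathbb N\}$. As $\lambda\downarrow0$, the limits decrease to some $\kappa_*>0$. By Lemma \ref{lem:ergodic}(b), these limits are unchanged if $v_0$ is replaced by any sequence $v\to v_0$.

The next lemma says that the mean stress is $\kappa_*$ times the mean strain. We prove it by testing with the corrector minus its local average, a device used for time-dependent environments in \cite{LOY}.

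\begin{lemma}\label{lem:flux}
Along this subsequence let $v\to v_0$, and let $\psi=e^{i(kj+\omega\tau)}$ with $k,\omega\to0$. Let $\gamma=0$, or else let $\gamma=1$ and $\psi=1$. Suppose that $w$ has finite moments in each system, and that $w$ and $\eta=\gamma+\nabla w$ satisfy
\begin{gather}
(\cL+\tfrac12\partial^*\partial)w+\nabla^*\sa\eta=s,\qquad\|s\|_2=o(1),\label{eq:w}\\
\la\eta,\sa\eta\ra+\|\partial w\|_2^2+(|k|+|\omega|)\|w\|_{3/2}=O(1).\label{eq:wbound}
\end{gather}
Then $\la\psi,\sa\eta\ra=\kappa_*\la\psi,\eta\ra+o(1)$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on the bound in \eqref{eq:wbound}. Fix $\ell$ and put $\lambda=\ell^{-5}$. Write $\chi=\chi_\lambda$, $J=J_\lambda$, $M=M_\ell$ and $\zeta=(1-M)\chi$. By \eqref{eq:coercive} and \eqref{eq:wbound},
\begin{equation}\label{eq:w32}
\|\Theta^{-1/2}\eta\|_2+\|\eta\|_{3/2}+\|\nabla(\overline\psi w)\|_{3/2}\le C,\qquad\|(1-M)(\overline\psi w)\|_{3/2}\le C\ell .
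\end{equation}
Test \eqref{eq:w} with $\psi\zeta$, and test \eqref{eq:chi} with $(1-M)(\overline\psi w)$. The operator $\cL$ is symmetric and commutes with $M$ and $\psi$. We obtain
\begin{align*}
\la\psi\zeta,\cL w\ra+\tfrac12\la\partial(\psi\zeta),\partial w\ra+\la\nabla(\psi\zeta),\sa\eta\ra&=o(1),\\
\la\psi\zeta,\cL w\ra+\tfrac12\la\partial\zeta,\partial(\overline\psi w)\ra+\la(1-M)J,\nabla(\overline\psi w)\ra+\lambda\la\zeta,\overline\psi w\ra&=0 .
\end{align*}
The two terms containing $\partial$ differ by $\frac12\la\zeta,[\overline\psi,\partial^*\partial]w\ra$. This is at most a constant times $\|\zeta\|_3(|\omega|\|\partial w\|_2+\omega^2\|w\|_{3/2})=o(1)$. Hence
\begin{equation}\label{eq:tested}
\la\nabla(\psi\zeta),\sa\eta\ra=\la(1-M)J,\nabla(\overline\psi w)\ra+\lambda\la\zeta,\overline\psi w\ra+o(1).
\end{equation}

We now move $\psi$ through the gradients and through $\sa$. On the left side, $\nabla(\psi\zeta)$ may be replaced by $\psi\nabla\zeta$, since $k\to0$. On the right side,
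\[
\nabla(\overline\psi w)_j=\overline\psi_j(\nabla w)_j+(1-e^{ik})(\overline\psi w)_{j+1}.
\]
By \eqref{eq:w32}, the second term contributes $O(|k|\ell\|J\|_3)=o(1)$. In the first term $\nabla w$ may be replaced by $\eta$, because $(1-M)J$ has mean zero and $\psi=1$ if $\gamma\ne0$. Also, \eqref{eq:ar} gives
\[
\|[\sa,\psi](1+\nabla\chi)\|_3\lesssim\lambda^{-1}\sum_rr^{-\sigma}\min(1,|k|r)=o(1),
\]
so that $\la\psi J,\eta\ra=\la\psi,\sa\eta\ra+\la\psi\nabla\chi,\sa\eta\ra+o(1)$. The term $\la\psi\nabla\chi,\sa\eta\ra$ now appears on both sides of \eqref{eq:tested} and cancels. What remains is
\[
\la\psi,\sa\eta\ra=\la\psi MJ,\eta\ra-\la\psi M\nabla\chi,\sa\eta\ra-\lambda\la\chi,(1-M)(\overline\psi w)\ra+o(1).
\]
By \eqref{eq:chibounds}, $\|\chi\|_3\le\|\chi\|_2^{1/2}\|\chi\|_6^{1/2}\lesssim\lambda^{-3/4}$. Using \eqref{eq:w32} and $\sa\le\Theta$, we arrive at
\begin{equation}\label{eq:three}
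\big|\la\psi,\sa\eta\ra-\kappa(\lambda)\la\psi,\eta\ra\big|\lesssim\|\Theta^{1/2}(MJ-\kappa(\lambda))\|_2+\|\Theta^{1/2}M\nabla\chi\|_2+\lambda^{1/4}\ell+o(1).
\end{equation}

The third term equals $\ell^{-1/4}$. In the first two terms we replace $\lambda$ by $\lambda_0=\ell_0^{-5}$, where $\ell_0\le\ell$. By \eqref{eq:Cauchy}, this costs at most $C(\kappa(\lambda_0)-\kappa(\lambda))^{1/2}+C/\ell$. For fixed $\lambda_0$, the first term then tends to zero as $\beta\to\infty$ and $\ell\to\infty$, by Lemma \ref{lem:ergodic}(a). The second is at most $C/(\lambda_0\ell)$, because $M\nabla$ is a telescoping sum. Letting $\beta\to\infty$, then $\ell\to\infty$, and then $\ell_0\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:G}]
We apply Lemma \ref{lem:flux} twice. In both cases $w$ has finite moments by the Feynman--Kac formula, since $S''$ is bounded below by a positive constant in each system.

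\smallskip
\emph{The compressibility.} Let $w=-\cH^{-1}\nabla^*\sa1$ and $\eta=1+\nabla w$. By \eqref{eq:HS},
\[
\frac1N\partial_v^2F^\eps_\mu=\la1,\sa\eta\ra=\la\eta,\sa\eta\ra+\big\la w,(\cL+\tfrac12\partial^*\partial+W)w\big\ra\le\la1,\sa1\ra\le C .
\]
Thus \eqref{eq:wbound} holds, and \eqref{eq:w} holds with $s=-Ww$, as $\|Ww\|_2^2\lesssim\mu T^2$. Since $\la1,\eta\ra=1$, we get $N^{-1}\partial_v^2F_\mu^\eps\to\kappa_*$ for every sequence $v\to v_0$.

So for each $\delta>0$ there is a neighborhood of $v_0$ on which $|N^{-1}\partial_v^2F^\eps_\mu-\kappa_*|\le\delta$ for all large $\beta$ in the subsequence. By Lemma \ref{lem:F}, on this neighborhood $\fe(v)-\frac12(\kappa_*-\delta)v^2$ is convex and $\fe(v)-\frac12(\kappa_*+\delta)v^2$ is concave. Hence $\fe''(v_0)$ exists and equals $\kappa_*>0$. As $v_0$ is arbitrary, $\fe''$ exists everywhere, and the same bounds show that it is continuous. In particular $\kappa_*$ does not depend on the subsequence.

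\smallskip
\emph{The two-point function.} Let $0<|k|\le KT$ and $\omega=O(T)$. Put $w=T\cH^{-1}\psi$ and $\eta=\nabla w$. By \eqref{eq:HS} and \eqref{eq:IR}, $\la w,\cH w\ra=T^2G^\eps=O(1)$. So \eqref{eq:w} holds with $s=T\psi-Ww$.

To verify \eqref{eq:wbound} it remains to bound $T\|w\|_{3/2}$. Let $P$ be the Fourier multiplier $u(\cdot/T)$, where $u\in C_c^\infty(-1,1)$ and $u(0)=1$. Then $\|Pw\|_2^2\lesssim\la w,Ww\ra/(\mu T^2)$. The kernel of $P$ has total mass one and absolute first moment $O(\beta)$, so $\|(1-P)w\|_{3/2}\lesssim\beta\|\eta\|_{3/2}$. With \eqref{eq:coercive} this gives $T\|w\|_{3/2}=O(1)$.

Now test $\cH w=T\psi$ with $\psi$. We have $\cL\psi=0$, $\la\psi,w\ra=TG^\eps$ and $\la\psi,\eta\ra=(e^{ik}-1)TG^\eps$. With $\omega_\eps=|e^{i\eps\omega}-1|/\eps$, Lemma \ref{lem:flux} gives
\[
1=\big(\tfrac12\omega_\eps^2+\mu T^2\big)G^\eps+\frac{e^{-ik}-1}T\la\psi,\sa\eta\ra
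=\big(\tfrac12\omega_\eps^2+\kappa_*|e^{ik}-1|^2+\mu T^2\big)G^\eps+o(1).
\]
We may take $\eps$ so small that $T^2|G-G^\eps|=o(1)$. Thus every sequence of parameters $(\beta,k,\omega)$ as in the theorem has a subsequence along which the claim holds. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:final}

Let $v=v_0=1/\rho$. Since $e(\rho)=\rho\,\fe(1/\rho)$, Theorem \ref{thm:G} shows that $e\in C^2$ and $\rho^3e''(\rho)=\fe''(v)>0$. In particular $\sqrt{2\fe''(v)}=\rho c$.

Put $\Delta_\mu=(F_\mu(\beta)-F_\mu(2\beta))/N$. By \eqref{eq:N}, Lemma \ref{lem:F} and Proposition \ref{prop:gapped},
\begin{equation}\label{eq:ends}
\ff(v,\beta)-\ff(v,2\beta)=\Delta_0+O(\beta^{-3}),\qquad\limsup_{\beta\to\infty}\beta^2|\Delta_{K^2}|\le CK^{-2}.
\end{equation}
We compute $\Delta_{K^2}-\Delta_0$ from \eqref{eq:flow}. Write $b=m\beta$ with $m\in\{1,2\}$, and let
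\[
\Omega=\Omega(y,\mu)=\sqrt{(\rho cy)^2+2\mu}.
\]
The bound \eqref{eq:IR} passes to the limit $\eps\to0$. Together with Theorem \ref{thm:G}, it shows that for $\mu>0$ and $k/T\to y\in(-K,K)$
\[
\frac Tb\sum_\omega G(k,\omega)\longrightarrow\frac1m\sum_{l\in\Z}\frac2{(2\pi l/m)^2+\Omega^2}=\frac{\coth(m\Omega/2)}\Omega .
\]
By \eqref{eq:IR}, the left side is at most $C+C((k/T)^2+\mu)^{-1}$. This bound decreases in $|k|$ and is integrable in $(k/T,\mu)$ over $[-K,K]\times(0,K^2]$. Since $NT\to\infty$, dominated convergence gives
\begin{align*}
\lim_{\beta\to\infty}\beta^2(\Delta_{K^2}-\Delta_0)&=\int_{-K}^K\frac{\dd y}{2\pi}\int_0^{K^2}\frac{\coth(\Omega/2)-\coth\Omega}{2\Omega}\,\dd\mu\\
&=\int_{-K}^K\big[\Phi(\Omega(y,K^2))-\Phi(\rho c|y|)\big]\frac{\dd y}{2\pi},
\end{align*}
where $\Phi(\Omega)=\log(1-e^{-\Omega})-\frac12\log(1-e^{-2\Omega})$ and we used $\dd\mu=\Omega\,\dd\Omega$. The first term in the bracket contributes $O(Ke^{-K})$. Combining this with \eqref{eq:ends} and letting $K\to\infty$, we obtain
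\[
\lim_{\beta\to\infty}\beta^2\big(\ff(v,\beta)-\ff(v,2\beta)\big)=\int_\R\Phi(\rho c|y|)\frac{\dd y}{2\pi}=-\frac34\cdot\frac\pi{6\rho c}.
\]
Finally, $\ff(v,b)\to\fe(v)$ as $b\to\infty$. Therefore
\[
\ff(v,\beta)-\fe(v)=\sum_{i\ge0}\big(\ff(v,2^i\beta)-\ff(v,2^{i+1}\beta)\big)=-\frac{\pi T^2}{6\rho c}+o(T^2).
\]
Multiplying by $\rho$ gives \eqref{eq:main}. \qed

\begin{thebibliography}{99}\small

\bibitem{Aff} I. Affleck, Universal term in the free energy at a critical point and the conformal anomaly, \emph{Phys. Rev. Lett.} 56 (1986).

\bibitem{AW} S. Armstrong and W. Wu, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, arXiv:1909.13325.

\bibitem{BE} D. Bakry and M. \'Emery, Diffusions hypercontractives, \emph{S\'eminaire de Probabilit\'es XIX} (1985).

\bibitem{BGPS} G. Benfatto, G. Gallavotti, A. Procacci and B. Scoppola, Beta function and Schwinger functions for a many fermions system in one dimension, \emph{Commun. Math. Phys.} 160 (1994).

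\bibitem{BM} G. Benfatto and V. Mastropietro, Universality relations in non-solvable quantum spin chains, arXiv:0907.2837.

\bibitem{BCN} H. Bl\"ote, J. Cardy and M. Nightingale, Conformal invariance, the central charge, and universal finite-size amplitudes at criticality, \emph{Phys. Rev. Lett.} 56 (1986).

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, \emph{J. Funct. Anal.} 22 (1976).

\bibitem{COPC} R. Citro, E. Orignac, S. De Palo and M. L. Chiofalo, Evidence of Luttinger-liquid behavior in one-dimensional dipolar quantum gases, \emph{Phys. Rev. A} 75 (2007).

\bibitem{CGS} M. Correggi, A. Giuliani and R. Seiringer, Validity of the spin-wave approximation for the free energy of the Heisenberg ferromagnet, \emph{Commun. Math. Phys.} 339 (2015).

\bibitem{Dar} P. Dario, Hydrodynamic limit for a class of degenerate convex $\nabla\varphi$-interface models, arXiv:2409.20405.

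\bibitem{DLP} T. C. Dorlas, J. T. Lewis and J. V. Pul\'e, The Yang--Yang thermodynamic formalism and large deviations, \emph{Commun. Math. Phys.} 124 (1989).

\bibitem{FGJMOT} S. Fournais, T. Girardot, L. Junge, L. Morin, M. Olivieri and A. Triay, The free energy of dilute Bose gases at low temperatures interacting via strong potentials, preprint (2024).

\bibitem{FS} S. Fournais and J. P. Solovej, The energy of dilute Bose gases, \emph{Ann. of Math.} 192 (2020).

\bibitem{FSp} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Commun. Math. Phys.} 185 (1997).

\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, \emph{Ann. Probab.} 29 (2001).

\bibitem{HHNST} F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer and A. Triay, The free energy of dilute Bose gases at low temperatures, preprint (2023).

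\bibitem{HHST} F. Haberberger, C. Hainzl, B. Schlein and A. Triay, Upper bound for the free energy of dilute Bose gases at low temperature, preprint (2024).

\bibitem{Hal} F. D. M. Haldane, Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids, \emph{Phys. Rev. Lett.} 47 (1981).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994).

\bibitem{Koz} K. K. Kozlowski, Low-$T$ asymptotic expansion of the solution to the Yang--Yang equation, \emph{Lett. Math. Phys.} 104 (2014).

\bibitem{Lan} L. D. Landau, Theory of the superfluidity of helium II, \emph{Phys. Rev.} 60 (1941).

\bibitem{LOY} C. Landim, S. Olla and H.-T. Yau, Convection--diffusion equation with space--time ergodic random flow, \emph{Probab. Theory Related Fields} 112 (1998).

\bibitem{LHY} T. D. Lee, K. Huang and C. N. Yang, Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties, \emph{Phys. Rev.} 106 (1957).

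\bibitem{MO} J.-C. Mourrat and F. Otto, Anchored Nash inequalities and heat kernel bounds for static and dynamic degenerate environments, \emph{J. Funct. Anal.} 270 (2016).

\bibitem{OAI} OpenAI, Ground-state condensation in the dilute hard-sphere gas; Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas, preprints (2026), github.com/openai/math.

\bibitem{Rue} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{Sut} B. Sutherland, Quantum many-body problem in one dimension: thermodynamics, \emph{J. Math. Phys.} 12 (1971).

\bibitem{Wang} F.-Y. Wang, Harnack inequalities on manifolds with boundary and applications, \emph{J. Math. Pures Appl.} 94 (2010).

\bibitem{Wet} C. Wetterich, Exact evolution equation for the effective potential, \emph{Phys. Lett. B} 301 (1993).

\bibitem{YY} C. N. Yang and C. P. Yang, Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction, \emph{J. Math. Phys.} 10 (1969).

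\bibitem{YauYin} H.-T. Yau and J. Yin, The second order upper bound for the ground energy of a Bose gas, \emph{J. Stat. Phys.} 136 (2009).

\end{thebibliography}

\end{document}
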